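\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\renewcommand{\Re}{\mathop{\rm Re}\nolimits}
\renewcommand{\Im}{\mathop{\rm Im}\nolimits}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\im}{{\rm i}}
\newcommand{\sech}{\operatorname{sech}}
\newcommand{\He}{{\rm He}}
\newcommand{\jt}{\langle t\rangle}
\numberwithin{equation}{section}

\begin{document}

\title{On the rigidity of large solutions of the pure power NLS on the line near the cubic exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
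We prove a Liouville theorem for large solutions of the nonlinear Schr\"odinger equation (NLS) with pure power nonlinearity of exponent $p$ on the line. Fix an arbitrarily large ball of exponentially localized data. If $p\neq3$ is close enough to $3$, every nonzero solution issued from this ball, other than a soliton, loses mass at a positive speed in at least one direction of time. Consequently, solitons are the only nonzero states in the ball which arise as local limits of finite energy solutions. There are no symmetry, smallness or spectral hypotheses. The main step is a Fermi Golden Rule valid for every multisoliton bound state of the cubic NLS: these states must vanish somewhere, and their zeros radiate as soon as the exponent is changed.
\end{abstract}

\section{Introduction}

Our subject is the focusing NLS
\begin{equation}\label{eq:nls}
\im\partial_tu+\partial_x^2u=-f(u)\text{ where }f(u)=2|u|^{p-1}u,\quad x\in\R,\quad 1<p<5 .
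\end{equation}
The factor $2$ can be removed by multiplying $u$ by a constant. Solutions are always understood in $C^0(\R,H^1(\R,\C))$. They conserve Mass, Momentum and Energy,
\[
\mathbf M(u)=\int|u|^2,\qquad \mathbf P(u)=\Im\int\overline u\,u_x,\qquad \mathbf E(u)=\int|u_x|^2-\frac4{p+1}|u|^{p+1}.
\]
The ground states are
\[
\phi_\omega(x)=\Big(\frac{(p+1)\omega}{4}\Big)^{\frac1{p-1}}\sech^{\frac2{p-1}}\Big(\frac{p-1}2\sqrt\omega\,x\Big),\qquad\omega>0,
\]
and we call \emph{solitons} the solutions $e^{\im(vx/2-v^2t/4+\omega t+\vartheta)}\phi_\omega(x-vt-y)$, as well as their values at a fixed time. They are orbitally stable \cite{CL,W}.

For $p\neq3$ one expects much more: whatever part of a solution does not disperse should converge to solitons. This is false for the integrable exponent $p=3$. For example, the datum $2\sech x$ generates the breather of Satsuma and Yajima \cite{SY},
\begin{equation}\label{eq:SY}
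4e^{\im t}\,\frac{\cosh3x+3e^{8\im t}\cosh x}{\cosh4x+4\cosh2x+3\cos8t},
\end{equation}
and there are similar bound states made of any number of solitons. The question is whether any such object exists when $p\ne3$. We use a weak notion of absence of dispersion, which asks for no periodicity, no compactness and no rate.

\begin{definition}
A solution $u$ is \emph{nondispersive}, with velocity $v\in\R$, if
\begin{equation}\label{eq:nd}
\lim_{|t|\to\infty}\int_{|x-vt|>a|t|}|u(t,x)|^2dx=0\text{ for every }a>0 .
\end{equation}
\end{definition}

For $\Lambda\ge1$ we set
\[
\mathcal B_\Lambda:=\{u\in H^1(\R,\C)\ |\ \|u_x\|_{L^2}\le\Lambda,\ \|e^{|x|/\Lambda}u\|_{L^2}\le\Lambda\}.
\]
These sets increase with $\Lambda$ and their union is dense in $H^1$. Our main result is the following.

\begin{theorem}[Liouville Theorem]\label{thm:main}
For any $\Lambda\ge1$ there exists $\varepsilon(\Lambda)\in(0,1/2)$ such that, if $0<|p-3|<\varepsilon(\Lambda)$, any nondispersive solution of \eqref{eq:nls} with $u(0)\in\mathcal B_\Lambda$ is either zero or a soliton.
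\end{theorem}

It has the following consequence for arbitrary solutions of finite energy.

\begin{theorem}[Local Limits]\label{thm:limits}
Let $0<|p-3|<\varepsilon(\Lambda)$ and let $u$ be any solution of \eqref{eq:nls}. Suppose that $t_n\to+\infty$, $x_n\in\R$ and $u(t_n,\cdot+x_n)\rightharpoonup U_0$ weakly in $H^1$. If $U_0\in\mathcal B_\Lambda$, then $U_0$ is either zero or a soliton.
\end{theorem}

\begin{remark}
Both theorems fail at $p=3$, by \eqref{eq:SY}. For all $p\ne3$ near $3$, the solution with datum $2\sech x$ loses mass at positive speed. Moreover no solution at all has $2\sech x$, or any nearby element of a fixed $\mathcal B_\Lambda$, among its local limits. Notice that \eqref{eq:nd} concerns both directions of time. For $t\to+\infty$ alone it is satisfied by the logarithmic two-solitons of Nguyen \cite{Ng}.
\end{remark}

\begin{remark}
Soliton resolution predicts Theorem \ref{thm:limits} for all $p\ne3$ and without the condition $U_0\in\mathcal B_\Lambda$. We do not prove this, nor the asymptotic stability of the ground states for all $p\neq 3$. The number $\varepsilon(\Lambda)$ comes from a compactness argument and is not explicit.
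\end{remark}

The positive results for \eqref{eq:nls} with $p\neq3$ which motivate this paper concern a small neighborhood of the ground states. Cuccagna and Maeda proved asymptotic stability under even perturbations for $0<|p-3|\ll1$ in \cite{CM1} and, under hypotheses on the linearization, for other exponents in \cite{CM2,CM3}. See Martel \cite{Ma} and Rialland \cite{Ri} for other perturbations of the cubic NLS. These papers use the virial method of Kowalczyk et al.\ \cite{KMM} and the nonlinear Fermi Golden Rule (FGR), which goes back to Sigal \cite{Si}. The FGR is the nonvanishing of one coefficient in the expansion of the radiation in powers of the internal mode. At third order it is verified in \cite{CM2}, for generic $p$, by analytic continuation to $p=3$, and the limited smoothness of $f$ is what stops that paper at fourth order. For large solutions there is no small amplitude in which to expand. Virial identities exclude breathers in several regimes, see Alejo and Corcho \cite{AC}, but not those of large mass and negative energy such as \eqref{eq:SY}. We do not know of an earlier classification of large nondispersive solutions of \eqref{eq:nls} for any $p\ne3$.

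Here the lack of smoothness of $f$ is the source of the FGR. The derivative of $f$ in $p$ at $p=3$ is $u|u|^2\log|u|^2$, which is singular where $u=0$. We show that every cubic bound state other than a soliton has a \emph{vortex}, an isolated zero in the $(t,x)$ plane around which the phase winds. We then show that every vortex, however degenerate, emits waves whose amplitude decays only like a power of the frequency, and that the rest of the solution cannot cancel them. For zeros of high order the last point is arithmetic and uses the Lindemann--Weierstrass theorem.

Several ideas come from elsewhere. The use of a Liouville theorem to identify local limits is due to Martel and Merle \cite{MM}. The closest precedents of Theorem \ref{thm:main} are the theorems of Denzler \cite{De} and Birnir et al.\ \cite{BMW} on the nonpersistence of sine--Gordon breathers, also based on first order obstructions. The evolution of scattering data under perturbations is classical, see \cite{KN,KM} and, for a rigorous treatment of the defocusing case, \cite{DZ}. That zeros of $u$ cause a loss of regularity was exploited by Cazenave et al.\ \cite{CDW}. Section \ref{sec:loc} is in the spirit of the convexity arguments behind the asymptotic velocity in $N$--body scattering \cite{DG}, and it uses a lemma of Kenig et al.\ \cite{KPV}. In Section \ref{sec:local} we use the factorization of the linearization from \cite{CGNT,Ma}.

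\section{The scattering transform}

\begin{notation}
From now on $|p-3|\le1/2$. We set $\jt=\sqrt{1+t^2}$, $\sigma_3={\rm diag}(1,-1)$, $\widehat u(k)=\int e^{-\im kx}u\,dx$ and $\langle u,v\rangle=\Re\int u\overline v$. For a solution $u$ we write $\varrho=|u|^2$ and $J=2\Im(\overline uu_x)$, so that
\begin{equation}\label{eq:cons}
\varrho_t+J_x=0,\qquad J_t+\partial_x\big(4|u_x|^2-\varrho_{xx}-c_p|u|^{p+1}\big)=0,\qquad c_p=\frac{4(p-1)}{p+1}.
\end{equation}
If $u(0)\in\mathcal B_\Lambda$, then $\|u(t)\|_{H^1}\le C(\Lambda)$, and the variance $\mathcal V=\int x^2\varrho$ satisfies
\begin{equation}\label{eq:virial}
\mathcal V(t)\le C(\Lambda)\jt^2,\qquad\mathcal V''=8\|u_x\|_{L^2}^2-2c_p\|u\|_{L^{p+1}}^{p+1}.
\end{equation}
\end{notation}

For $u\in L^1(\R)$ and $k\in\R$ let $\Psi^\pm=m^\pm e^{\im kx\sigma_3/2}$ be the Jost solutions of
\begin{equation}\label{eq:ZS}
\partial_x\Psi=\Big(\frac{\im k}2\sigma_3+Q\Big)\Psi,\qquad Q=\begin{pmatrix}0&u\\-\overline u&0\end{pmatrix},\qquad\lim_{x\to\pm\infty}m^\pm=1,
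\end{equation}
see \cite{ZS,FT}. They take values in $SU(2)$ and depend continuously on $u\in L^1$. We denote by $b$ and $d$ the entries $(1,2)$ and $(2,2)$ of the $x$--independent matrix $(\Psi^+)^{-1}\Psi^-$. The columns $\Psi_1^+,\Psi_2^-$ and $d=\det(\Psi_1^+,\Psi_2^-)$ extend to $\Im k>0$. At a zero $k_j$ of $d$ we have $\Psi_2^-=\gamma_j\Psi_1^+$ with $\gamma_j\ne0$. Under the cubic flow $d$ is constant, while $b(k)$ and $\gamma_j$ are multiplied by $e^{-\im k^2t}$ and $e^{-\im k_j^2t}$. Since $Q$ is skew--Hermitian, any vector solution $\psi$ of \eqref{eq:ZS} with $k\in\C$ satisfies
\begin{equation}\label{eq:growth}
|\psi(x)|\le e^{|\Im k||x-y|/2}|\psi(y)|.
\end{equation}

We write $f(u)=2|u|^2u+(p-3)g_p(|u|)u$, where
\[
g_p(s)=2\,\frac{s^{p-1}-s^2}{p-3}\text{ for }p\neq3,\qquad g_3(s)=s^2\log s^2 .
\]
This function is continuous in $(p,s)$, and $|g_p(s)|\lesssim s$ for bounded $s\geq0$. We set
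\begin{equation}\label{eq:S}
S_p(t,k):=\int g_p(|u(t,x)|)\big[(\Psi^+)^{-1}\sigma_3Q\Psi^-\big]_{12}\,dx .
\end{equation}

\begin{lemma}\label{lem:b}
For a solution of \eqref{eq:nls} with finite variance and $k\in\R$,
\[
\partial_t\big(e^{\im k^2t}b\big)=\im(p-3)e^{\im k^2t}S_p .
\]
\end{lemma}

\begin{proof}
The differential of $b$ on $L^1$ is $\delta b=\int[(\Psi^+)^{-1}\delta Q\,\Psi^-]_{12}dx$. On the cubic vector field it gives $-\im k^2b$, while $\delta u=\im g_pu$ corresponds to $\delta Q=\im g_p\sigma_3Q$. To justify the chain rule, mollify $u$ in $x$. The mollified function is $C^1$ in time with values in every $W^{l,1}$, and it solves the cubic NLS with a forcing term which converges in $L^1$ to $(p-3)g_p(|u|)u$. We then pass to the limit in the integrated identity.
\end{proof}

The following facts are classical, see \cite{ZS,FT} and, for zeros of any multiplicity, \cite{ADM}.

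\begin{proposition}[Reflectionless Solutions]\label{prop:IST}
Let $U\ne0$ solve the cubic NLS, with $U(0)\in\mathcal B_\Lambda$ and $b\equiv0$. Then $d=\prod_j\big(\frac{k-k_j}{k-\overline{k_j}}\big)^{n_j}$, a finite nonempty product with distinct $k_j$ and $\Im k_j>0$, and we have the following.
\begin{enumerate}
\item[(1)] There is a solution $\Omega=\sum_jq_j(t,x)e^{\im k_jx-\im k_j^2t}$ of $\im\Omega_t+\Omega_{xx}=0$, with $q_j$ a polynomial of degree exactly $n_j-1$ in $x$, such that
\begin{equation}\label{eq:GLM}
U(t,x)=\big[(1+\mathcal C\overline{\mathcal C})^{-1}\Omega(t,x+\cdot)\big](0).
\end{equation}
Here $\mathcal C$ is the finite rank operator on $L^2(0,\infty)$ with kernel $\Omega(t,x+y+y')$, and $\overline{\mathcal C}=\mathcal C^*$.
\item[(2)] The entries of $m^+-1$ are linear combinations of $(k-k_j)^{-a}$ and $(k-\overline{k_j})^{-a}$, $1\le a\le n_j$. Their coefficients are obtained by solving the same finite linear system as in \eqref{eq:GLM}. Also $m^-=m^+{\rm diag}(1/d,d)$.
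\item[(3)] If $k_j=\im\mu_j$ for all $j$, then $\mathbf M(U)=2\sum n_j\mu_j$ and $\mathbf E(U)=-\frac23\sum n_j\mu_j^3$.
\item[(4)] If $\sum n_j=1$, then $U$ is a soliton.\qed
\end{enumerate}
\end{proposition}

\section{Compactness argument and proof of Theorems \ref{thm:main} and \ref{thm:limits}}

We deduce the theorems from four propositions, which are proved in the following sections. The first one turns the qualitative condition \eqref{eq:nd} into bounds uniform in $p$.

\begin{proposition}[Localization]\label{prop:loc}
There is $C=C(\Lambda)$ such that any nondispersive solution with velocity $0$ and $u(0)\in\mathcal B_\Lambda$ satisfies, for all $t\in\R$,
\begin{align}
&\int\exp\Big(\frac{|x|}{C\jt^{19/20}}\Big)|u(t,x)|^2dx\le C,\label{eq:loc1}\\
&\|e^{|x|/\Lambda}u(t)\|_{L^2}\le\exp\big(C\jt^{39/40}\big).\label{eq:loc2}
\end{align}
\end{proposition}

\begin{proposition}\label{prop:limit}
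Let $u$ be any solution, $t_n\to+\infty$ and $u(t_n,\cdot+x_n)\rightharpoonup U_0$ in $H^1$. Then the solution with datum $U_0$ is nondispersive.
\end{proposition}

We set $R(t):=C_0\jt^{39/40}$ with $C_0=C_0(\Lambda)$ large. Then \eqref{eq:loc1} gives
\begin{equation}\label{eq:R}
\int e^{|x|/R(t)}|u|^2dx\le C,\qquad\int_{|x|>R(t)}e^{|x|/R(t)}|u|\,dx\le\frac14 .
\end{equation}

\begin{lemma}\label{lem:dk}
For $u$ as in Proposition \ref{prop:loc}, $k\in\R$ and $l\ge0$, we have
\[
|\partial_k^lb(t,k)|+|\partial_k^lS_p(t,k)|\le C(l,\Lambda)R(t)^l.
\]
\end{lemma}

\begin{proof}
Let $R=R(t)$ and $|\Im k|\le1/R$. By \eqref{eq:R}, the Volterra series for $m^\pm$ converges and is uniformly bounded on $\pm x\ge R$. By \eqref{eq:growth}, $|\Psi^\pm|\le Ce^{|x|/(2R)}$ on $\R$. The same holds for the inverses, since the determinants equal $1$. So by \eqref{eq:R}, $b$ and $S_p$ are holomorphic and uniformly bounded in the strip. We conclude by Cauchy's estimates.
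\end{proof}

Let $\varphi\in C_c^\infty(\R\setminus\{0\})$. Integrating by parts $l$ times in $k$ we get
\begin{equation}\label{eq:ibp}
\Big|\int\varphi\,e^{\im k^2t}b\,dk\Big|+\Big|\int\varphi\,e^{\im k^2t}S_p\,dk\Big|\le C(l,\Lambda,\varphi)\jt^{-l/40}.
\end{equation}
So we can define the distribution which plays the role of the FGR constant,
\[
\Gamma_p[u](\varphi):=\int_\R\Big(\int\varphi(k)e^{\im k^2t}S_p(t,k)\,dk\Big)dt .
\]
We call \emph{bound state} a nonzero nondispersive solution of the cubic NLS with velocity $0$ and datum in some $\mathcal B_\Lambda$.

\begin{proposition}[Fermi Golden Rule]\label{prop:FGR}
If $U$ is a bound state and is not a soliton, then $\Gamma_3[U]$ has unbounded support. In particular $\Gamma_3[U]\neq0$.
\end{proposition}

\begin{proposition}[Local Rigidity]\label{prop:rigid}
Let $p_n\to3$ and let $u_n$ be nondispersive solutions for the exponent $p_n$, with velocity $0$ and $u_n(0)\in\mathcal B_\Lambda$. Suppose that $u_n(0)$ converges in $H^1$ to $0$ or to $e^{\im\vartheta}\mu\sech(\mu(x-y))$ with $\mu>0$. Then for large $n$, $u_n$ is zero or a soliton.
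\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that $p_n\to3$, $p_n\ne3$, and that $u_n$ are nondispersive solutions with data in $\mathcal B_\Lambda$ which are neither zero nor solitons. By Galilei transformations we make their velocities equal to $0$. Then $\int|x|\varrho_n=o(|t|)$ by \eqref{eq:nd} and \eqref{eq:virial}. Since $\frac d{dt}\int x\varrho_n=2\mathbf P(u_n)$, the new momentum is $0$. Hence the transformation has not increased $\|\partial_xu_n(0)\|_{L^2}$, and the data are still in $\mathcal B_\Lambda$.

We integrate Lemma \ref{lem:b} against $\varphi$ and over $t\in\R$. The boundary terms vanish by \eqref{eq:ibp}. As $p_n\ne3$, this gives $\Gamma_{p_n}[u_n]=0$.

By \eqref{eq:loc1}, the $H^1$ bound and Ascoli's theorem, a subsequence converges in $L^\infty\cap L^2(\langle x\rangle^2dx)$, locally uniformly in time, to a solution $U$ of the cubic NLS. It satisfies \eqref{eq:loc1} and $U(0)\in\mathcal B_\Lambda$, so it is zero or a bound state. The functions \eqref{eq:S} converge pointwise. Thus $\Gamma_3[U]=0$ by \eqref{eq:ibp} and dominated convergence. By Proposition \ref{prop:FGR}, $U$ is zero or a soliton at rest.

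The variances and the $L^{p_n+1}$ norms converge locally uniformly in time. Testing the identity in \eqref{eq:virial} with a function of $t$, we get $\mathbf E(u_n)\to\mathbf E(U)$. Hence $u_n(0)\to U(0)$ in $H^1$, and Proposition \ref{prop:rigid} yields a contradiction.
\end{proof}

Theorem \ref{thm:limits} follows from Theorem \ref{thm:main} and Proposition \ref{prop:limit}.

\section{Proof of Propositions \ref{prop:loc} and \ref{prop:limit}}\label{sec:loc}

Let $u\ne0$ be a solution with $\|\,|u(t)|\,\|_{H^1}\le B$ for all $t$, a bound which is invariant under Galilei transformations. By \eqref{eq:cons} there is a globally Lipschitz function $H$ on $\R^2$, unique up to a constant, with
\[
\partial_tH(t,x)=\int_x^\infty J(t,y)dy,\qquad\partial_xH(t,x)=-\int_x^\infty\varrho(t,y)dy .
\]
If the variance is finite we take $H=\int(y-x)_+\varrho\,dy$. For $s\ge1$ and $t\ge0$ let
\[
\ell(t)=(t+s)^{19/20},\qquad L(t)=(t+s)^{1/2},\qquad\psi(\xi)=\log(1+e^\xi).
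\]
We denote by $\widetilde H(t,\cdot)$ the convolution of $H(t,\cdot)$ with the even probability density $L^{-1}\psi''(\cdot/L)$. This amounts to replacing $(y-x)_+$ by $L\psi((y-x)/L)$, and $0\le\widetilde H-H\le\mathbf ML$.

\begin{lemma}[Comparison]\label{lem:comp}
There is $s_0(B)$ with the following property. Let $s\ge s_0$, $A\ge\mathbf M(u)$ and let $a(t)$ be affine. If
\[
\widetilde H(t,x)\le a(t)+A\ell(t)e^{-x/\ell(t)}\text{ for all }x\in\R
\]
holds at $t=0$ and at $t=T$, then it holds for all $t\in[0,T]$.
\end{lemma}

\begin{proof}
Let $D(t,\sigma)=\widetilde H(t,\sigma\ell(t))-a(t)-A\ell(t)e^{-\sigma}$. As $\sigma\to-\infty$, $D\to-\infty$ uniformly on $[0,T]$. As $\sigma\to+\infty$, $\widetilde H(t,\sigma\ell)$ tends uniformly to $H(0,+\infty)\in[-\infty,\infty)$, which is at most $\min\{a(0),a(T)\}$. So if the lemma fails, $D$ attains a positive maximum at some $(t,\sigma)$ with $0<t<T$.

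Put $x=\sigma\ell$ and $m=Ae^{-\sigma}$. From $\partial_\sigma D=0$ we get $m=-\partial_x\widetilde H\le\mathbf M$, hence $\sigma\ge0$. By maximality in $\sigma$,
\[
\widetilde H(t,x+r)+\widetilde H(t,x-r)-2\widetilde H(t,x)\le m\ell\big(2\cosh(r/\ell)-2\big)\le mr^2\ell^{-1}e^{r/\ell}.
\]
For $r\ge L$ the left hand side is at least $cr\int_{|y-x|\le r/2}\varrho$. Thus, for $s_0$ large and all $N\ge1$,
\begin{equation}\label{eq:shell}
\int_{|y-x|\le NL}\varrho\lesssim m\frac L\ell e^{N/8},\qquad\sup_{|y-x|\le NL}|u|^{p-1}\lesssim\Big(\frac L\ell\Big)^{1/4}e^{N/32}.
\end{equation}
The second bound follows from the first, from $p\ge2$ and from $\|u\|_{L^\infty(I)}^2\lesssim B\|u\|_{L^2(I)}$ for $|I|\geq1$.

Now keep $\sigma$ fixed and let $\xi=(y-\sigma\ell)/L$ and $\nu=\sigma\ell'+\xi L'$. Applying \eqref{eq:cons} twice with the weight $L\psi(\xi)$, whose derivatives are bounded, we obtain
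\begin{align*}
\partial_t^2D={}&m|\ell''|+\sigma|\ell''|\int\psi'(\xi)\varrho+\frac1L\int\psi''(\xi)\,|2u_y-\im\nu u|^2\\
&+\int\Big(L''(\psi-\xi\psi')-L^{-3}\psi^{(4)}-c_pL^{-1}\psi''|u|^{p-1}\Big)\varrho .
\end{align*}
The terms in the first line are nonnegative. The functions $\psi-\xi\psi'$, $\psi''$, $\psi^{(4)}$ are $O(e^{-|\xi|/2})$, and $|L''|\le L^{-3}$. Summing \eqref{eq:shell} over $N$,
\[
\partial_t^2D\ge\frac m\ell\Big(\frac{19}{400}(t+s)^{-1/10}-C(t+s)^{-1}-C(t+s)^{-9/80}\Big)>0
\]
for $s_0$ large. This is impossible at an interior maximum.
\end{proof}

\begin{proof}[Proof of \eqref{eq:loc1}]
Take $s=\max\{s_0,\Lambda^2\}$ and $A=\Lambda^2$. Since $L\psi(z/L)\le\ell\psi(z/\ell)\le\ell e^{z/\ell}$, we have $\widetilde H(0,x)\le A\ell(0)e^{-x/\ell(0)}$. By \eqref{eq:nd} and \eqref{eq:virial},
\[
\widetilde H(T,x)\le\int|y|\varrho(T)+\mathbf ML(T)+\mathbf M(-x)_+\le o(T)+A\ell(T)e^{-x/\ell(T)}.
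\]
We apply Lemma \ref{lem:comp} with $a(t)=\epsilon t$ and $T$ large, and then let $\epsilon\to0$. We get $H(t,x)\le A\ell e^{-x/\ell}$ for $t\ge0$, whence $\int_{x+\ell}^\infty\varrho\le Ae^{-x/\ell}$. Reflection in $x$ and time reversal complete the proof.
\end{proof}

\begin{proof}[Proof of \eqref{eq:loc2}]
We use the following lemma from \cite{KPV}, see also \cite[Lemma 1]{EKPV}. There are absolute constants $\epsilon_0,C$ such that, if $u\in C^0([0,T],L^2)$ solves $\im u_t+u_{xx}+Wu=F$ with $\|W\|_{L^1_tL^\infty_x}\le\epsilon_0$, then for $\Theta=\beta x$ and any $\beta\in\R$,
\begin{equation}\label{eq:KPV}
\sup_{[0,T]}\|e^\Theta u\|_{L^2}\le C\Big(\|e^\Theta u(0)\|_{L^2}+\|e^\Theta u(T)\|_{L^2}+\int_0^T\|e^\Theta F\|_{L^2}dt\Big),
\end{equation}
whenever the right hand side is finite. The hypotheses and the norms are invariant under scaling, Galilei transformations and the pseudoconformal map $(t,x)\mapsto(t,x)/(1+ct)$. So \eqref{eq:KPV} also holds for
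\[
\Theta(t,x)=\beta\,\frac{x-Vt}{1+ct},\qquad c>0,\quad V\in(0,1].
\]
Take $\beta=1/\Lambda$, $W=2|u|^{p-1}1_{|x|>R(t)}$ and $F=-f(u)1_{|x|\le R(t)}$. By \eqref{eq:loc1} and the $H^1$ bound, $\|W\|_{L^1(\R,L^\infty)}\le\epsilon_0$ when $C_0$ is large. Choose $c=C_1T^{-1/20}$, with $C_1$ so large that \eqref{eq:loc1} bounds the term at time $T$.

We have $\|e^\Theta F\|_{L^2}\lesssim\exp\big(\beta\frac{R(t)-Vt}{1+ct}\big)$, and $R(t)\le Vt/2$ for $t\ge CV^{-40}$. For these $t$ the exponential is at most $e^{-\beta Vt/4}+e^{-\beta V/(4c)}$. Hence the integral in \eqref{eq:KPV} is at most $\exp(CV^{-39})+CTe^{-\beta V/(4c)}$. Letting $T\to\infty$, Fatou's lemma gives
\[
\|e^{\beta x}u(t)\|_{L^2}\le\exp(\beta Vt+CV^{-39})\text{ for }t\ge0.
\]
We choose $V=\jt^{-1/40}$ and use the two symmetries again.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:limit}]
We have $\widetilde H(t,x)\le\widetilde H(t,0)+\mathbf M\ell e^{-x/\ell}$. So we can apply Lemma \ref{lem:comp} with $A=\mathbf M$ and with $a$ interpolating $\widetilde H(0,0)$ and $\widetilde H(T,0)$. Since $L$ is concave, $g(t)=H(t,0)$ satisfies
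\begin{equation}\label{eq:AC}
g(t)-g(0)\le\frac tT\big(g(T)-g(0)\big)+C\jt^{19/20}\text{ for }0\le t\le T .
\end{equation}
By the symmetries of \eqref{eq:nls}, this holds with the same $C$ for $g(t)=H(t_*\pm t,x_*\pm vt)$ and any $t_*,x_*,v$. It follows that $\limsup g(t)/t\le\liminf g(T)/T$. Thus $\mathsf h(v)=\lim_{t\to+\infty}H(t,vt)/t$ exists.

We may assume $U_0\ne0$. By \eqref{eq:cons}, $\int\min\{1,|x|/(Vt)\}\varrho(t)\le o(1)+C/V$ as $t\to+\infty$. So $x_n/t_n$ is bounded, and we may assume $x_n/t_n\to v$. Fix $(t,x)$ and consider the segment from $(t_n,x_n+x)$ to $(t_n+t,x_n+x+vt)$. We apply \eqref{eq:AC} forward from its earlier endpoint, with $T\to\infty$, and backward from its later endpoint, down to time $0$. As $H$ is Lipschitz, the two long chords have asymptotic slope $\mathsf h(v)$. Therefore
\[
\limsup_{n\to\infty}\big|H(t_n+t,x_n+x+vt)-H(t_n,x_n+x)-t\,\mathsf h(v)\big|\le C\jt^{19/20}.
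\]
By local compactness and uniqueness in $L^\infty_tH^1_x$, $u(t_n+t,\cdot+x_n)\to U(t)$ in $L^2_{\rm loc}$, where $U$ is the solution with datum $U_0$. Taking the second difference at $x=-r,0,r$ and using $H_{xx}=\varrho$, we get
\[
\Big|\int\Big(1-\frac{|y-vt|}r\Big)_+|U(t)|^2dy-\int\Big(1-\frac{|y|}r\Big)_+|U_0|^2dy\Big|\le\frac{C\jt^{19/20}}r .
\]
With $r=a|t|$ and conservation of mass, this gives \eqref{eq:nd}.
\end{proof}

\section{Bound states and their vortices}\label{sec:vortex}

In this section and the next $U$ is a bound state, and constants may depend on $U$.

\begin{lemma}
We have $b\equiv0$, and the zeros of $d$ are $k_j=\im\mu_j$ with $\mu_j>0$.
\end{lemma}

\begin{proof}
Since $e^{\im k^2t}b$ does not depend on $t$, \eqref{eq:ibp} gives $b\equiv0$. By \eqref{eq:R}, the vectors $m_1^+(R(t),k_j)$ and $m_2^-(-R(t),k_j)$ have length between $1/2$ and $2$. Then \eqref{eq:growth} gives $\big|\log|\gamma_j(t)|\big|\lesssim R(t)=o(|t|)$. But $|\gamma_j(t)|=|\gamma_j(0)|e^{t\Im k_j^2}$, so $\Re k_j=0$.
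\end{proof}

Let $\mu=\mu_1$ be the smallest of the $\mu_j$ and let $U^*(t,x)=\overline{U(\overline t,\overline x)}$. The equation for $\Omega$ reads $\partial_tq_j=-2\im\mu_j\partial_xq_j+\im\partial_x^2q_j$. So for some $c_+\neq0$,
\begin{equation}\label{eq:q}
q_1(t,x)=c_+(x-2\im\mu t)^{n_1-1}+\text{terms of lower total degree}.
\end{equation}
We solve the linear system in Proposition \ref{prop:IST} by Cramer's rule and, for large $\Re x$, by a Neumann series. We do the same for the bound state $U(t,-x)$. This gives the following properties.
\begin{enumerate}
\item[(P1)] $U=\mathcal N/\mathcal D$ with $\mathcal N,\mathcal D$ entire and $\mathcal D=\det(1+\mathcal C\mathcal C^*)\ge1$ on $\R^2$. The functions $\mathcal N(t,\cdot)$ lie in a fixed finite dimensional space spanned by functions $x^ae^{\lambda x}$ with $\lambda\in\R$.
\item[(P2)] As $\Re x\to+\infty$ with $|\Im x|\le1$, and locally uniformly in $t\in\C$,
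\[
U(t,x)=c_+x^{n_1-1}e^{\im\mu^2t-\mu x}(1+o(1)).
\]
A formula of the same type holds as $\Re x\to-\infty$. In particular $U(t,\cdot)$ has finitely many real zeros, and they are bounded locally uniformly in $t$.
\item[(P3)] For any $t_0\in\R$ there is $\delta_0>0$ such that $U,U^*,m^\pm$ are bounded holomorphic functions of $(t,x,1/k)$ for $|t-t_0|,|\Im x|,|1/k|<\delta_0$, with $m^\pm=1$ at $1/k=0$.
\end{enumerate}

We will use the Hermite polynomials $\He_n=(y-\partial_y)^n1$, whose zeros are real and simple, and $\widetilde\He_n=(y+\partial_y)^n1=\im^{-n}\He_n(\im y)$.

\begin{lemma}\label{lem:branches}
Let $U(t_0,x)=c(x-x_0)^n+O((x-x_0)^{n+1})$ with $t_0,x_0\in\R$, $n\ge1$ and $c\ne0$. In the variables $t=t_0+\im r^2/2$ and $x=x_0+ry$, we have for bounded $y$
\begin{equation}\label{eq:blow}
U=c\,r^n\big(\He_n(y)+O(r)\big),\qquad U^*=\overline c\,r^n\big(\widetilde\He_n(y)+O(r)\big).
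\end{equation}
The zeros of $U(t,\cdot)$ and of $U^*(t,\cdot)$ near $x_0$ are holomorphic functions of $r$,
\[
X_h=x_0+hr+O(r^2)\text{ and }X_h^*=x_0+\im hr+O(r^2),\text{ where }\He_n(h)=0 .
\]
For odd $n$, $X_0$ is holomorphic in $t$ and $X_0^*(t)=\overline{X_0(\overline t)}$.
\end{lemma}

\begin{proof}
Give weight $2$ to $t-t_0$ and weight $1$ to $x-x_0$. The part of lowest weight in the Taylor series of $U$ solves the free equation, so it is determined by its restriction to $t=t_0$. Hence it equals $ce^{\im(t-t_0)\partial_x^2}(x-x_0)^n=cr^n\He_n(y)$. This gives \eqref{eq:blow}, and the implicit function theorem gives the branches. By uniqueness $X_h(-r)=X_{-h}(r)$, so $X_0$ is even in $r$.
\end{proof}

We take $\arg r=-\pi/4$ for real $t>t_0$ and $\arg r=\pi/4$ for real $t<t_0$. Then the $X_h$ with $h\ne0$ are not real, and half of them lie on each side of the real axis.

\begin{lemma}
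The zeros of $U$ in $\R^2$ are isolated.
\end{lemma}

\begin{proof}
Otherwise some branch $X_0(t)$ is real for real $t$. Extend it to a real analytic curve of zeros $\xi(t)$ on a maximal interval. If this interval had a finite endpoint $t_1$, then by (P2) the curve would converge to a zero of $U(t_1,\cdot)$. By Lemma \ref{lem:branches} it would coincide with the branch $X_0$ at that zero, and so it would extend further. Hence $\xi$ is defined on $\R$.

Let $Y(t)=\int_{\xi(t)}^\infty x\varrho\,dx$. By \eqref{eq:cons}, $Y''=2|U_x(t,\xi(t))|^2$. This is not identically zero, since multiple zeros are isolated by Lemma \ref{lem:branches}. So $Y$ is convex and nonconstant, whereas $Y=o(|t|)$ by \eqref{eq:loc1}. This is a contradiction.
\end{proof}

We give a zero the \emph{index} $\iota=1$ if $n$ is odd and $X_0(t)$ passes from the lower to the upper half plane as $t$ increases, $\iota=-1$ if it passes in the opposite direction, and $\iota=0$ in all other cases. A \emph{vortex} is a zero with $\iota\ne0$.

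\begin{proposition}\label{prop:vortex}
A bound state without vortices is a soliton.
\end{proposition}

\begin{proof}
\emph{Step 1: the mean phase.} Outside a discrete set of times, $U(t,\cdot)$ has no real zeros. At such times let $\theta(t,x)$ be the continuous argument of $e^{-\im\mu^2t}U(t,x)$ with $\theta(t,+\infty)=\arg c_+$. By (P1) and Rolle's theorem, any function $\Re(e^{\im\alpha}\mathcal N(t,\cdot))$ which is not identically zero has a bounded number of real zeros. Hence $\theta$ is bounded, uniformly in $(t,x)$.

As $t\to t_0^\pm$, the increment of $\theta$ across a zero $x_0$ of $U(t_0,\cdot)$ is determined by the number of branches $X_h$ in each half plane. If $\iota=0$ these numbers are the same before and after $t_0$. So $\theta$ has no jump in $t$ away from the zeros, and
\[
\mathcal I(t):=\int\theta\varrho\,dx
\]
extends to a bounded continuous function on $\R$. At the times without zeros, using $J=2\varrho\theta_x$, \eqref{eq:virial} and Proposition \ref{prop:IST}(3),
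\begin{align*}
\mathcal I'&=\int\big(2|U|^4-|U_x|^2\big)-\mu^2\mathbf M+2\int\varrho\,\theta_x^2\\
&\ge\frac14\mathcal V''-3\mathbf E-\mu^2\mathbf M=\frac14\mathcal V''+2\sum_jn_j\mu_j(\mu_j^2-\mu^2).
\end{align*}
Since $\mathcal V\ge0$, there are $T_l^\pm\to\pm\infty$ with $\liminf(\mathcal V'(T_l^+)-\mathcal V'(T_l^-))\ge0$. We integrate over $[T_l^-,T_l^+]$. As $\mathcal I$ is bounded, $\im\mu$ is the only zero of $d$, and
\begin{equation}\label{eq:mono}
\liminf_{l\to\infty}\big(\mathcal I(T_l^+)-\mathcal I(T_l^-)\big)\ge0 .
\end{equation}

\emph{Step 2: the phase at large times.} Let $N=n_1$, $z=x-2\im\mu t$ and $\alpha=\mu^2t+\arg(c_+z^{N-1})$. We claim that
\begin{equation}\label{eq:phase}
\arg(e^{-\im\alpha}U(t,x))\to0\text{ as }|t|\to\infty,\text{ uniformly for }x\ge-R(t).
\end{equation}
For $x\ge R(t)$ this follows from \eqref{eq:GLM} and \eqref{eq:q}, which give $U=\Omega+O(|\Omega|^3)$ with $\Omega\to0$.

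Let $|x|\le R(t)$. With $\varphi_a(y)=y^ae^{-\mu y}/a!$, the kernel of $\mathcal C$ is
\[
e^{\im\mu^2t-\mu x}\sum_{0\le a,a'<N}\partial_x^{a+a'}q_1\ \varphi_a\otimes\varphi_{a'},\qquad\partial_x^aq_1=c_+z^{N-1-a}\big((N-1)_a+O(|z|^{-1})\big),
\]
where $(m)_a=m(m-1)\cdots(m-a+1)$. For $l\le N$, Vandermonde's formula gives
\[
\det\big((N-1)_{a+a'}\big)_{0\le a,a'<l}=\prod_{a<l}(N-1)_a\prod_{a<a'<l}(a-a'),
\]
which is nonzero and has sign $(-1)^{l(l-1)/2}$. So the leading principal minor of order $l$ of $(\partial_x^{a+a'}q_1)$ is asymptotic to a positive multiple of $(c_+z^{N-1})^l(-z^{-2})^{l(l-1)/2}$. All the other minors of order $l$ are smaller by a factor $O(|z|^{-1})$. Furthermore $\arg(-z^{-2})\to0$, because $R(t)=o(|t|)$.

Let $\lambda_1,\dots,\lambda_N$ be the Laguerre functions obtained by orthonormalizing $\varphi_0,\dots,\varphi_{N-1}$. They are real and $\lambda_l(0)^2=2\mu$. With $\Phi_l=\lambda_1\wedge\dots\wedge\lambda_l$, we have shown that
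\[
\textstyle\bigwedge^l(e^{-\im\alpha}\mathcal C)=\kappa_l\big(\Phi_l\otimes\Phi_l+o(1)\big)\text{ with }\kappa_l=\kappa_l(t,x)>0 .
\]
The kernel of $e^{-\im\alpha}\mathcal C$ is symmetric, so it has a Takagi factorization $\sum s_l\,e_l\otimes e_l$, with orthonormal $e_l$ and $s_1\ge\dots\ge s_N>0$. Comparing the largest singular components of the exterior powers, we get $e_1\wedge\dots\wedge e_l=\pm\Phi_l+o(1)$ for all $l$. Hence $e_l=\pm\lambda_l+o(1)$. By \eqref{eq:GLM},
\[
e^{-\im\alpha}U=\sum_l\frac{s_l}{1+s_l^2}\,e_l(0)^2=\sum_l\frac{s_l}{1+s_l^2}\,(2\mu+o(1)),
\]
which proves \eqref{eq:phase}.

\emph{Step 3: conclusion.} By \eqref{eq:phase} and continuity from $x=+\infty$, we have $\theta=\arg c_++(N-1)\arg z+o(1)$ for $x\ge-R(t)$, with the principal value of $\arg z$. For $|x|\le R(t)$, $\arg z\to\mp\pi/2$ as $t\to\pm\infty$, and the mass outside this interval tends to $0$. So $\mathcal I(+\infty)-\mathcal I(-\infty)=-(N-1)\pi\mathbf M$. By \eqref{eq:mono}, $N=1$.
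\end{proof}

\section{The Fermi Golden Rule: proof of Proposition \ref{prop:FGR}}

We begin with the integral which measures the emission from a zero of odd order $n\ge3$. Set $P_n=\He_n^2\,\widetilde\He_n$.

\begin{lemma}\label{lem:arith}
For odd $n\ge3$, summing over the positive zeros $h$ of $\He_n$,
\[
I_n:=\sum_{h>0}\int_0^\infty\!\!\int_{-h}^hs^{3n+2}e^{-s^2/2-\im sy}P_n(y)\,dy\,ds\neq0 .
\]
\end{lemma}

\begin{proof}
By parity we may integrate in $s$ over $\R$ and divide by $2$. This integral equals $\sqrt{2\pi}(-\im)^{3n+2}\He_{3n+2}(y)e^{-y^2/2}$. For any $n\geq2$ define the odd polynomial
\[
W_n=\sum_{j=0}^{3n}P_n^{(j)}\,\He_{3n+1-j}\in\Z[y].
\]
By telescoping, $(W_ne^{-y^2/2})'=-P_n\He_{3n+2}e^{-y^2/2}$. So $I_n$ is a nonzero multiple of $\sum_{h>0}W_n(h)e^{-h^2/2}$. Suppose that $I_n=0$. By the Lindemann--Weierstrass theorem \cite[Theorem 1.4]{Ba}, exponentials of distinct algebraic numbers are linearly independent over the algebraic numbers. Hence $W_n$ vanishes at all the zeros of $\He_n$, and $\He_n$ divides $W_n$ in $\Z[y]$.

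Let $N$ be odd. The coefficients of $\He_N$ and $\widetilde\He_N$ other than the leading one are $\pm2^{-j}N\frac{(N-1)!}{j!(N-2j)!}$ with $j\geq1$, and so they are multiples of $N$. Since $y^N$ commutes with $\partial_y$ modulo $N$,
\begin{equation}\label{eq:cong}
\He_{m+N}\equiv y^N\He_m,\qquad\widetilde\He_{m+N}\equiv y^N\widetilde\He_m\pmod N .
\end{equation}
Take $N=n-2$. Then $\He_n(1)\equiv\He_2(1)=0$ and $W_n\equiv y^{6N}W_2$. From $P_2=y^6-y^4-y^2+1$ we compute $W_2(1)=96-192-672+720=-48$. So $n-2$ divides $48$, which leaves $n=3$ and $n=5$.

For $n=3$ we have $P_3=y^9-3y^7-9y^5+27y^3$. At $y=\sqrt3$ the terms of $W_3$ with $j\le1$ vanish, and those with $j\ge5$ are multiples of $5\sqrt3$. Therefore
\[
W_3(\sqrt3)/\sqrt3\equiv432\cdot60+6480\cdot48+18576\cdot12\equiv2\pmod5,
\]
a contradiction.

For $n=5$ we compute modulo $7$ and modulo $\He_5/y$. With $w=y^2$ we have $w^2=3w-1$, hence $w^4=-1$, and
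\[
P_5\equiv y^{15}+4y^{13}+y^{11}+y^7+4y^5+y^3\pmod7 .
\]
Only $2\le j\le6$ contribute to $W_5$, and $\He_{16-j}\equiv y^7\He_{9-j}$ by \eqref{eq:cong}. The term $j=4$ vanishes, and the others are
\[
\begin{array}{c|cccc}
j&2&3&5&6\\\hline
P_5^{(j)}&y(2w+1)&3-2w&1&3y^7\\
\He_{9-j}&y^7&w+4&2-3w&y(w-3)
\end{array}
\]
Thus $W_5\equiv y^7(2w+3)$. This is nonzero because $y$ is invertible, again a contradiction.
\end{proof}

Let $U$ be a bound state which is not a soliton. By Proposition \ref{prop:vortex} it has a vortex. A time translation multiplies $\Gamma_3[U]$ by a smooth unimodular function, so we may assume that the vortex is $(0,x_1)$. Let $x_1,\dots,x_m$ be all the real zeros of $U(0,\cdot)$.

\begin{lemma}\label{lem:exp}
For small $\tau>0$ there are constants $a_{j,l}$ such that, for every $N$ and for $k\to+\infty$,
\[
\mathcal M(k):=\int_{-\tau}^\tau e^{\im k^2t}S_3(t,k)\,dt=\sum_{j=1}^me^{-\im kx_j}\sum_{0\le l<N}a_{j,l}k^{-l}+O(k^{-N}).
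\]
The constants $a_{1,l}$ are not all zero.
\end{lemma}

\begin{proof}
\emph{Step 1: integration in $x$.} By \eqref{eq:S}, $S_3=\int e^{-\im kx}G\log(UU^*)\,dx$, where
\[
G(t,x,1/k)=U^2U^*\,m_{22}^+m_{22}^--U(U^*)^2\,m_{12}^+m_{12}^- .
\]
By (P2) and (P3), $G$ is holomorphic and decays exponentially in $\Re x$, and
\begin{equation}\label{eq:G}
G=U^2U^*+O\big(k^{-1}(|U|+|U^*|)^3\big).
\end{equation}
Fix $\delta<\delta_0/2$ such that $U(0,\cdot)$ has no nonreal zeros in $|\Im x|\le2\delta$. Take $\tau$ so small that for complex $|t|\le\tau$ the zeros of $UU^*$ in this strip are the branches of Lemma \ref{lem:branches}, each within $\delta/2$ of its $x_j$, and that none of them is real when $t\neq0$ is real.

For real $0<|t|\le\tau$ we move the contour to $\Im x=-\delta$. We cut the strip along the segment joining each zero $Y$ in the lower half plane to the corresponding point $x_j-\im\delta$. The logarithm jumps by $2\pi\im$ across each cut, and it is $O(\langle x\rangle)$ on the new contour. So, uniformly in $t$,
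\begin{equation}\label{eq:cuts}
S_3(t,k)=2\pi\im\sum_Y\int_{x_j-\im\delta}^{Y}e^{-\im kx}G\,dx+O(e^{-\delta k}).
\end{equation}

\emph{Step 2: integration in $t$.} In each term of \eqref{eq:cuts} we rotate the segment from $0$ to $\pm\tau$ onto the segment from $0$ to $\im\tau$, continuing $Y$ analytically. On the connecting quarter circle $\Im Y\le-c+C\Im t$ with $c>0$. The integrand there is $O(e^{-k^2\Im t+k\Im Y})=O(e^{-ck})$.

The contributions of $t>0$ and $t<0$ now lie on the same segment, with opposite orientations. The zeros in the lower half plane are the following:
\begin{itemize}
\item $X_h$ with $h>0$ for $t>0$, and $X_h$ with $h<0$ for $t<0$;
\item $X_h^*$ with $h<0$ for both signs of $t$, so that these terms cancel;
\item for odd $n$, one of $X_0$ and $X_0^*$, which is the same for both signs of $t$ unless $\iota\ne0$.
\end{itemize}
Writing $t=\im r^2/2$, we find that, up to $O(e^{-ck})$, $\mathcal M(k)$ is the sum over $j$ of
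\begin{equation}\label{eq:Mj}
\mathcal M_j(k)=-2\pi\int_0^{\sqrt{2\tau}}re^{-k^2r^2/2}\Big(\sum_{h>0}\int_{X_{-h}}^{X_h}+\ \iota\int_{X_0}^{X_0^*}\Big)e^{-\im kx}G\,dx\,dr .
\end{equation}
Substitute $x=x_j+ry$ and $r=s/k$. The exponentials become $e^{-\im kx_j}e^{-s^2/2-\im sy}$, while $G$ and the endpoints of the $y$ integrals are holomorphic in $s/k$ and $1/k$. We expand in powers of $1/k$. The remainder of order $N$ is $O(k^{-N}\langle s\rangle^{C_N}e^{Cs-s^2/2})$, and this gives the asymptotic expansion.

\emph{Step 3: the leading term at the vortex.} Let $n$ and $c$ be as in Lemma \ref{lem:branches} at $(0,x_1)$. Then $n$ is odd.

If $n\ge3$, we use \eqref{eq:blow}, \eqref{eq:G} and $X_0^*-X_0=O(r^2)$. The term with $\iota$ is $O(k^{-3n-4})$, and
\[
\mathcal M_1(k)=-2\pi c|c|^2I_n\,e^{-\im kx_1}k^{-3n-3}+O(k^{-3n-4}).
\]
Here $I_n\neq0$ by Lemma \ref{lem:arith}.

If $n=1$, only the term with $\iota=\pm1$ is present in \eqref{eq:Mj}. We have $\Delta:=X_0^*-X_0=\gamma t^l(1+O(t))$ for some $\gamma\ne0$ and $l\ge1$. On the segment from $X_0$ to $X_0^*$ we have $x-x_1=O(r^2)$ and
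\[
G=c|c|^2(x-X_0)^2(x-X_0^*)+O\big((r^2+k^{-1})|\Delta|^3\big).
\]
Since $\int_{X_0}^{X_0^*}(x-X_0)^2(x-X_0^*)dx=-\Delta^4/12$, we obtain
\[
\mathcal M_1(k)=\frac{\pi\iota}6c|c|^2\gamma^4\,2^{-4l}e^{-\im kx_1}k^{-8l-2}\Big(\int_0^\infty s^{8l+1}e^{-s^2/2}ds+o(1)\Big).
\]
In both cases the leading coefficient is nonzero.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:FGR}]
Let $l_0$ be the smallest index with $a_{1,l_0}\neq0$. Take a nonzero $\chi\ge0$ in $C_c^\infty((1,2))$ and set $\varphi_K(k)=K^{-1}\chi(k/K)e^{\im kx_1}$. By Lemma \ref{lem:dk} and integration by parts, for $|t|\ge\tau$ and $K\ge1$,
\[
\Big|\int\varphi_K\,e^{\im k^2t}S_3\,dk\Big|\le C_N\Big(\frac{R(t)}{K|t|}\Big)^N .
\]
So these times contribute $O(K^{-N})$ to $\Gamma_3[U](\varphi_K)$, for every $N>40$. In the expansion of Lemma \ref{lem:exp}, the terms with $j\ne1$ contribute $O(K^{-N})$ too, because $x_j\ne x_1$. Therefore
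\[
\Gamma_3[U](\varphi_K)=a_{1,l_0}K^{-l_0}\int\chi(k)k^{-l_0}dk+O(K^{-l_0-1}),
\]
which is nonzero for all large $K$.
\end{proof}

\section{Proof of Proposition \ref{prop:rigid}}\label{sec:local}

The point of the next lemma is that its conclusion does not involve the a priori size of $r$.

\begin{lemma}\label{lem:lev}
Fix $\beta,C_1>0$. Suppose that $\im r_t+r_{xx}=F$ on $\R^2$, with
\[
\sup_te^{-C_1R(t)}\|e^{\beta|x|}r(t)\|_{L^2}<\infty,\qquad\big\|e^{\beta|x|}(|F|+|F_x|)(t)\big\|_{L^1}\le\kappa e^{C_1R(t)} .
\]
Then $\|\cosh(\beta x/2)r(t)\|_{H^{5/4}}\le C\kappa e^{CR(t)}$, where $C$ depends only on $\beta$, $C_0$ and $C_1$.
\end{lemma}

\begin{proof}
The function $\widehat r(t,k)$ is holomorphic for $|\Im k|<\beta$, and $\partial_t(e^{\im k^2t}\widehat r)=-\im e^{\im k^2t}\widehat F$. If $\nu:=2|\Re k\Im k|>0$, then $e^{\im k^2t}\widehat r\to0$ in one of the two directions of time. Integrating in that direction,
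\[
|\widehat r(t,k)|\le\frac{C\kappa e^{CR(t)}}{1+|k|}\int_0^\infty e^{-\nu s+CR(s)}ds\le\frac{C\kappa e^{CR(t)}}{(1+|k|)\,\nu}\,e^{C\nu^{-39}} .
\]
We remove the singularities on the two axes by Levinson's theorem \cite[Ch.~VII.D.7]{Ko}. It says that the functions holomorphic in a rectangle and bounded by $\mathfrak M(|\Im k|)$ are uniformly bounded on compact subsets, provided $\mathfrak M$ is decreasing and $\int_0\log\log\mathfrak M<\infty$.

We apply it first to $k^2\widehat r$ on rectangles of unit width in $|\Re k|>1$. We apply it next, with the roles of the axes exchanged, to $\widehat r$ near the points $\pm\im\beta/2$. The maximum principle in $\{|\Re k|\le2,\ |\Im k|\le\beta/2\}$ then gives
\[
|\widehat r(t,k)|\le C\kappa e^{CR(t)}(1+|k|)^{-2}\text{ for }|\Im k|\le\beta/2 .
\]
We conclude by Plancherel's theorem on the lines $\Im k=\pm\beta/2$.
\end{proof}

We argue by contradiction and assume that no $u_n$ is zero or a soliton. We omit the index $n$ when convenient.

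Suppose first that $\epsilon:=\|u(0)\|_{H^1}\to0$. The conservation laws give $\|u(t)\|_{H^1}\lesssim\epsilon$, so $F=-f(u)$ satisfies $|F|+|F_x|\lesssim\epsilon^{p-2}|u|(|u|+|u_x|)$. By \eqref{eq:loc2}, Lemma \ref{lem:lev} applies to $r=u$ with $\kappa\lesssim\epsilon^{p-1}$. We get $0<\epsilon\lesssim\epsilon^{3/2}$, which is absurd.

Suppose now that the limit is a soliton. Let $\phi=\phi_\omega$ be the ground state for the exponent $p_n$ with the same mass as $u_n$, so that $\omega\to\mu^2$. We use standard modulation and the coercivity of $\mathbf E+\omega\mathbf M$ near $\phi$, see \cite{W}, whose constants are uniform for $(p,\omega)$ near $(3,\mu^2)$. For all $t$ we can write
\[
u=e^{\im\vartheta(t)}(\phi+\eta(t))(x-y(t)),\qquad\langle\eta,\im\phi\rangle=\langle\eta,\phi'\rangle=0,
\]
where, with $\epsilon:=\|\eta(0)\|_{H^1}$, we have $0<\epsilon\to0$ and
\[
\|\eta(t)\|_{H^1}+|\dot\vartheta-\omega|+|\dot y|\lesssim\epsilon .
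\]
Since $\mathbf M(u)=\mathbf M(\phi)$ and $\mathbf P(u)=0$, we also have $|\langle\eta,\phi\rangle|+|\langle\eta,\im\phi'\rangle|\lesssim\epsilon^2$. By \eqref{eq:R}, $|y(t)|\lesssim R(t)$.

Let $w=e^{\im\vartheta}\phi(x-y)$ and $r=u-w$. Then $\im r_t+r_{xx}=F$ with
\[
F=f(w)-f(u)+(\dot\vartheta-\omega)w+\im\dot yw_x .
\]
As $p\ge2$, $|F|+|F_x|\lesssim(|u|+|w|)(|r|+|r_x|)+\epsilon|w|$. By \eqref{eq:loc2}, Lemma \ref{lem:lev} applies with $\beta=\min\{1/\Lambda,\mu/2\}$ and $\kappa\lesssim\epsilon$. Thus
\begin{equation}\label{eq:eta}
\|\cosh(\beta x/2)\,\eta_n(t)/\epsilon_n\|_{H^{5/4}}\le Ce^{CR(t)}.
\end{equation}
The time derivative of $\eta_n/\epsilon_n$ is bounded in $H^{-1}$. So a subsequence converges in $H^1$, locally uniformly in time, to a function $\zeta=\zeta_1+\im\zeta_2$. It obeys the bound in \eqref{eq:eta}, and $\|\zeta(0)\|_{H^1}=1$.

From now on $\phi=\mu\sech(\mu x)$. Both $\zeta_1$ and $\zeta_2$ are orthogonal to $\phi$ and $\phi'$, and for some bounded real functions $\alpha_1,\alpha_2$ of $t$,
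\[
\partial_t\zeta_1=L_-\zeta_2+\alpha_2\phi',\qquad\partial_t\zeta_2=-L_+\zeta_1-\alpha_1\phi ,
\]
where $L_+=-\partial_x^2+\mu^2-6\phi^2$ and $L_-=-\partial_x^2+\mu^2-2\phi^2$. The operator $\mathsf S=\phi\,\partial_x\,\phi^{-1}$ satisfies
\[
\mathsf S^2L_+L_-=(-\partial_x^2+\mu^2)^2\,\mathsf S^2,
\]
see \cite{CGNT,Ma}. Since $\mathsf S\phi=0$ and $L_+\phi'=0$, the distribution $\xi=\mathsf S^2\zeta_2$ solves $\partial_t^2\widehat\xi=-(k^2+\mu^2)^2\widehat\xi$ for $|\Im k|<\beta/2$. When $k^2\notin\R$, every nonzero solution of this ODE grows exponentially in one direction of time. This is excluded by \eqref{eq:eta}, so $\xi=0$.

It follows that $\zeta_2(t)\in{\rm span}\{\phi,x\phi\}$, and $\zeta_2=0$ by orthogonality. Then $L_+\zeta_1=-\alpha_1\phi$, so $\zeta_1(t)\in{\rm span}\{\phi',\phi+x\phi'\}$. Since $\langle\phi+x\phi',\phi\rangle\ne0$, orthogonality gives $\zeta_1=0$. This contradicts $\|\zeta(0)\|_{H^1}=1$.\qed

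\end{document}
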